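\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\ls}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Self-similar asymptotics for large solutions of the defocusing wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\Box\phi+|\phi|^{p-1}\phi=0$ on $\R^{1+3}$ for data that decay only at the scale-invariant rate $|x|^{-2/(p-1)}$, assuming neither smallness nor symmetry. For $p>3$, homogeneous data with any smooth angular profile have exactly one solution of scale-invariant size, and it is self-similar. For $3<p\le5$, this solution attracts every solution whose data have the same tail up to a faster power. The convergence is pointwise and its rate is optimal. For $3<p<5$ we also prove the optimal pointwise decay when the tail is not asymptotically homogeneous. The proofs combine a dilation estimate for the relative energy with an iteration based on the fundamental solution.
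\end{abstract}

\maketitle

\section{Introduction}

We study defocusing waves whose data decay so slowly that the nonlinearity never becomes negligible. The aim is to find the object that replaces the free wave in their long-time description, together with the rate at which it is approached.

Consider the Cauchy problem
\begin{equation}\label{eq}
\Box\phi+f(\phi)=0\quad\text{on }(0,\infty)\times\R^3,\qquad (\phi,\pa_t\phi)|_{t=0}=(\phi_0,\phi_1),
\end{equation}
where $\phi$ is real, $\Box=\pa_t^2-\Delta$, $f(s)=|s|^{p-1}s$ and $p>3$. The equation is invariant under
\[
\phi\mapsto\lambda^a\phi(\lambda t,\lambda x),\qquad a:=\frac2{p-1}\in(0,1).
\]
Writing $x=r\omega$, the data fixed by this scaling are
\begin{equation}\label{hom}
\Phi_0=r^{-a}g_0(\omega),\qquad\Phi_1=r^{-a-1}g_1(\omega).
\end{equation}
Data with a nonzero tail of this form lie outside the critical Sobolev space, and they have infinite energy when $p\ge5$. Informally, our main theorem says that the tail alone determines the late-time behaviour, however large the tail and the rest of the data may be.

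\subsection*{History of the problem}
Smooth data give global $C^2$ solutions for $p<5$ \cite{Jor} and for $p=5$ \cite{Gri}. Pointwise decay for large localised data goes back to Strauss \cite{Str}. Yang \cite{Y} proved decay at the linear rate for $(1+\sqrt{17})/2<p<5$ when the energy is finite with a weight $r^\gamma$, where $\gamma$ is in particular larger than $1$. For a tail $r^{-k}$ this requires $k>1$. For $3<p<5$, Shen \cite{Sh} proved scattering without symmetry when $\gamma>(5-p)/2$, which corresponds to $k>(7-p)/4$. Both thresholds are strictly above the scaling exponent $a$.

At $k=a$, self-similar and asymptotically self-similar solutions have been constructed by fixed point arguments in \cite{Pe,Pl,RY,Hi,KO}, and recently for a weighted nonlinearity in \cite{Cu}. These arguments need small data. Radial self-similar solutions satisfy an ordinary differential equation \cite{KW}. For $p=7$, Krieger and Schlag \cite{KS} used that equation to build radial solutions that are large outside the light cone and stable under small perturbations. Particular solutions with forward self-similar behaviour have also been analysed for the focusing cubic equation \cite{DN} and for corotational wave maps \cite{BD}.

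For the Navier--Stokes equations, Jia and \v Sver\'ak \cite{JS} obtained self-similar solutions from arbitrarily large homogeneous data by using parabolic smoothing. For \eqref{eq}, as far as we know, existence and uniqueness were open for large nonradial data \eqref{hom}, and attraction of arbitrarily large perturbations was open even under radial symmetry. We settle these questions for $3<p\le5$.

\subsection*{Statement of the main theorems}
Let $u=t-r$ and $v=t+r$. We write $\phi_\lin$ and $\Phi_\lin$ for the free waves with data $(\phi_0,\phi_1)$ and $(\Phi_0,\Phi_1)$. We write $\cW H$ for the solution of $\Box z=H$ with zero data at $t=0$.

\begin{theorem}[The self-similar solution]\label{thm:ss}
Let $p>3$ and $g_0,g_1\in C^\infty(\Sp)$. Up to null sets, exactly one measurable function $\Phi$ on $\{t>0\}$ satisfies
\begin{equation}\label{mild}
\Phi=\Phi_\lin-\cW f(\Phi),\qquad v^a\Phi\in L^\infty .
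\end{equation}
It is continuous and homogeneous of degree $-a$. Whatever the data, it obeys
\begin{equation}\label{univ}
|\Phi(t,x)|\le\Big(\frac{a(2-a)}{t^2-r^2}\Big)^{a/2},\qquad r<t.
\end{equation}
\end{theorem}

\begin{theorem}[Main theorem]\label{thm:main}
Let $\Phi$ be as in Theorem \ref{thm:ss}, and let $a<k<1$. Suppose that $\phi_0,\phi_1$ are smooth and that
\begin{equation}\label{data}
\sum_{j\le2}r^j|\nabla^j(\phi_0-\Phi_0)|+\sum_{j\le1}r^{j+1}|\nabla^j(\phi_1-\Phi_1)|\ls r^{-k},\qquad r\ge1.
\end{equation}
\begin{enumerate}
\item If $3<p\le5$, the solution of \eqref{eq} satisfies, for all $t>0$ and all $x$,
\begin{equation}\label{main}
|\phi(t,x)-\Phi(t,x)|\ls(t+r)^{-k}.
\end{equation}
\item If $p>5$ and \eqref{eq} has a global $C^2$ solution, then $\lambda^a\phi(\lambda t,\lambda x)\to\Phi$ in $L^{p+1}_{\rm loc}(\{t>0\})$ as $\lambda\to\infty$.
\end{enumerate}
\end{theorem}

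\begin{theorem}[General critical tails]\label{thm:crit}
Let $3<p<5$. Suppose that $\phi_0,\phi_1$ are smooth and that
\begin{equation}\label{critdata}
\sum_{j\le2}r^j|\nabla^j\phi_0|+\sum_{j\le1}r^{j+1}|\nabla^j\phi_1|\ls r^{-a},\qquad r\ge1.
\end{equation}
Then $|\phi(t,x)|\ls(1+t+r)^{-a}$ for all $t\ge0$ and all $x$.
\end{theorem}

\begin{remark}[Optimality]
Take $\phi_0-\Phi_0=r^{-k}$ and $\phi_1=\Phi_1$ for $r\ge1$. At $r=Kt$, with $t\ge1$ and $K$ large, we have $\phi_\lin-\Phi_\lin\ge r^{-k}/2$. By \eqref{main}, the Duhamel terms differ there by $O(K^{-2}r^{-k})$. So $\sup_x|\phi-\Phi|\gtrsim t^{-k}$, and \eqref{main} is optimal. The rate in Theorem \ref{thm:crit} is attained whenever \eqref{data} holds with $(g_0,g_1)\ne0$.
\end{remark}

\begin{remark}[Vanishing tail]
If $g_0=g_1=0$, then \eqref{main} gives decay at the linear rate for every $k\in(a,1)$. In particular the scattering norm $\|\phi\|_{L^{2(p-1)}_{t,x}}$ is finite. For data of the form \eqref{data}, this lowers the thresholds of \cite{Y,Sh} to the scaling exponent.
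\end{remark}

\begin{remark}[Endpoints]
Our gain vanishes at the conformal power $p=3$, about which we make no claim. We also do not prove Theorem \ref{thm:crit} for $p=5$.
\end{remark}

\subsection{Outline of the paper and strategy of the proof}
\begin{itemize}
\item Section \ref{s:not} fixes notation, and Section \ref{s:pre} collects the linear estimates and the relative energy identity.
\item Section \ref{s:ss} proves Theorem \ref{thm:ss}. The profile solves a wave equation on $\Sp$ outside the light cone and an elliptic equation on $\Hy$ inside it.
\item Section \ref{s:ext} bounds $\phi$ outside a fixed outgoing cone.
\item Section \ref{s:int} treats the inside of that cone and proves Theorems \ref{thm:main} and \ref{thm:crit}.
\end{itemize}

\subsubsection*{Main novelties of the proof}
The potential $f'(\Phi)$ is large and scale-invariant. Gronwall's inequality applied to the usual energy of $\phi-\Phi$ therefore loses a large power of $t$. We use the dilation multiplier instead, because it produces no error term from differentiating $\Phi$. Convexity then limits the growth of the relative energy on a causal diamond of size $\lambda$ to $\lambda^{1-a}$, regardless of the size of $\Phi$. The scale-invariant growth is $\lambda^{2-2a}$. The gap between the two exponents gives uniqueness, and it gives a first gain in decay.

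Before applying this estimate we subtract the linear wave generated by the data and by all sources outside the light cone. The remainder vanishes on the cone, so the estimate for it can be read in any Lorentz frame. This is what makes the pointwise bounds uniform up to the cone.

Several ingredients come from earlier work. The dilation multiplier is due to Morawetz \cite{Mo}. Relative energies were used for \eqref{eq} by Struwe \cite{Stw}, and hyperbolic coordinates by Tataru \cite{Ta}. Section \ref{ss:crit} follows Yang \cite{Y} in combining the multiplier of Dafermos and Rodnianski \cite{DR} with Kirchhoff's formula on backward cones. Iterating with the positive fundamental solution goes back to John \cite{Jo}, see also \cite{MTT}. Looi \cite{L} starts such an iteration from a small gain supplied by a weighted energy estimate, as we do in Section \ref{s:int}.

\section{Notation}\label{s:not}

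Implicit constants may depend on the exponents and on the solutions under discussion, but never on the spacetime point. We set $F(s)=|s|^{p+1}/(p+1)$ and note that $ap=a+2$. Let
\[
S=t\pa_t+x\cdot\nabla,\qquad\Gamma=\{r<t\},\qquad\tau=(t^2-r^2)^{1/2}\ \text{ on }\Gamma.
\]
The solid backward light cone of $P$ in $\{t\ge0\}$ is denoted by $J(P)$. We have
\[
\cW H(t,x)=\frac1{4\pi}\int_0^t\!\int_{\Sp}H(t-\rho,x-\rho\omega)\,\rho\,d\omega\,d\rho,
\]
and we put $\cW_1H:=\cW(\one_{t>1}H)$.

\subsubsection*{The rest frame of a point}
For $P\in\Gamma$, let $t_P,r_P,U,V,\tau$ be the values of $t,r,u,v,\tau$ at $P$. Apply a boost taking $P$ to $(\tau,0)$. The part of the backward cone of $P$ that lies in $\Gamma$ becomes
\[
\{(\tau-\rho,-\rho n):\ \rho=\sigma\tau/2,\ 0\le\sigma<1,\ n\in\Sp\}.
\]
We give this set the probability measure $d\mu=d\sigma\,dn/4\pi$. By Lorentz invariance,
\begin{equation}\label{rest}
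\cW(\one_\Gamma H)(P)=\frac{\tau^2}4\int H\sigma\,d\mu .
\end{equation}

\section{Preliminaries, including the dilation estimate}\label{s:pre}

\subsection{Estimates for the fundamental solution}

\begin{lemma}\label{lem:fund}
Let $0<k<1$.
\begin{enumerate}
\item[(a)] If $|z_0|+r|\nabla z_0|+r|z_1|\le r^{-k}$, the free wave with data $(z_0,z_1)$ is $O(v^{-k})$.
\item[(b)] We have $\cW(v^{-2-k})\ls v^{-k}$. At points where $v\ge2s$, we have $\cW(\one_{v\le s}v^{-2-k})\ls s^{1-k}/v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $v^{1-k}-|u|^{1-k}\le2v^{-k}\min(r,t)$, the mean of $|\cdot|^{-k-1}$ over $\pa B(x,t)$ is
\[
\frac1{2rt}\int_{|u|}^vs^{-k}\,ds\ls v^{-k-1}.
\]
Kirchhoff's formula now gives (a). For radial $H$,
\begin{equation}\label{radial}
\cW H=\frac1{4r}\int_{|u|}^v\int_{-v'}^ur'H\,du'\,dv',\qquad r'=\frac{v'-u'}2\le v'.
\end{equation}
When $H=v^{-2-k}$ the inner integral is $O((v')^{-k})$, which gives the first part of (b). In the second part the integral vanishes unless $|u|\le s$, and then $r\ge v/4$.
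\end{proof}

Outside the light cone, a large potential of size $v^{-2}$ costs no power of $v$.

\begin{lemma}\label{lem:gron}
Let $0<k<1$. Let $D\subset\{u<0\}$ be compact, with $J(P)\subset D$ for every $P\in D$. If $z\in L^\infty(D)$ and
\[
|z|\le C_0v^{-k}+C_1\cW(v^{-2}|z|)\quad\text{on }D,
\]
then $|z|\le C(C_1,k)\,C_0v^{-k}$ on $D$.
\end{lemma}

\begin{proof}
Let $m=v^{-k}e^{Ku/v}$, which is comparable to $v^{-k}$. In \eqref{radial} we have $u/v'\le u/v$ and $r\ge v/2$. Hence
\[
\cW(v^{-2}m)\le\frac1{4rK}\int_{|u|}^v(v')^{-k}e^{Ku/v'}\,dv'\le\frac m{2K(1-k)}.
\]
Choose $K=C_1/(1-k)$, take the essential supremum of $|z|/m$, and absorb the last term.
\end{proof}

\subsection{The linear dilation estimate}

\begin{lemma}\label{lem:dil}
Let $H$ vanish outside $\Gamma$, and let $t^{2+a}H$ be bounded on bounded sets. Put $\chi=\cW H$. Then $(S+1)\chi\in L^2_{\rm loc}$, and for each $P\in\Gamma$
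\[
Q(P):=\int_{J(P)}H\,(S+1)\chi\,dx\,dt\ge0,
\]
the integral converging absolutely. If also $H$ vanishes for $t\le1$ and is continuous on $\Gamma\cap\{t>1\}$, then
\begin{equation}\label{hardy}
\tau^2\int\chi^2\,d\mu\ls Q(P).
\end{equation}
\end{lemma}

\begin{proof}
First let $H\in C_c^\infty(\Gamma)$. Since $S$ and $\Box$ are Lorentz invariant, we may take $P=(\tau,0)$. Put $\Psi=r\chi$ and $e=|\nabla_\omega\Psi|^2/(2r^2)$. Up to a divergence on $\Sp$,
\[
r^2\,\Box\chi\,(S+1)\chi=(4\Psi_{uv}-r^{-2}\Delta_\omega\Psi)\,S\Psi=\pa_v(2u\Psi_u^2+ve)+\pa_u(2v\Psi_v^2+ue).
\]
Integrate over $\{0\le u\le v\le\tau\}\times\Sp$. There is no contribution from $u=0$. The two contributions from the axis cancel, since $\Psi_u=-\Psi_v$ there. Thus
\[
Q(P)\ge\int_{\Sp}\int_0^\tau u\Psi_u^2\big|_{v=\tau}\,du\,d\omega=\pi\tau^2\int(1-\sigma)\big(\pa_\sigma(\sigma\chi)\big)^2d\mu .
\]
If $z(0)=0$, then $\int_0^1(z/\sigma)^2d\sigma\ls\int_0^1(1-\sigma)(z')^2d\sigma$. On $[0,\frac12]$ this is Hardy's inequality. On $[\frac12,1]$ it follows from $z(\sigma)^2\le|\log(1-\sigma)|\int_0^1(1-s)z'(s)^2ds$. This proves \eqref{hardy} for smooth $H$.

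To pass to general $H$, let $z$ be the free wave with data $(0,H(s))$ at time $s$. Then $(S+1)z-s\pa_tz$ is the free wave with data $(0,\operatorname{div}(xH(s))-H(s))$. By Hardy's inequality, and because $r\le s$ on the support of $H(s)$, this velocity has $\dot H^{-1}$ norm $O(s\|H(s)\|_{L^2})$. So
\[
\|(S+1)\chi(t)\|_{L^2}\ls\int_0^ts\|H(s)\|_{L^2}\,ds .
\]
Approximate $H$ by $H_j\in C_c^\infty(\Gamma)$, with $|H_j|\ls t^{-2-a}$ on $J(P)$, converging almost everywhere and at all points of continuity in $\Gamma$. The $L^2$ norms of $H_j(t)$ and $(S+1)\cW H_j(t)$ are $O(t^{-1/2-a})$ and $O(t^{3/2-a})$. Their product is integrable because $a<1$, so $Q$ passes to the limit. Under the additional hypothesis $\cW H_j\to\chi$ pointwise, and Fatou's lemma gives \eqref{hardy}.
\end{proof}

\subsection{The relative potential}
Given two functions $\phi$ and $\Phi$, set
\begin{equation}\label{rel}
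\psi=\phi-\Phi,\qquad h=f(\phi)-f(\Phi),\qquad G=F(\phi)-F(\Phi)-f(\Phi)\psi .
\end{equation}
Convexity of $F$ and Taylor's formula give
\begin{gather}
0\le G\le h\psi,\qquad G\sim(|\Phi|+|\psi|)^{p-1}\psi^2,\qquad|h|\ls(|\Phi|+|\psi|)^{p-1}|\psi|,\label{convex}\\
|2G-h\psi|\ls(|\Phi|+|\psi|)^{p-2}|\psi|^3.\label{cubic}
\end{gather}
Distinguishing whether or not $|z|$ is a small multiple of $|\psi|$, we also get, for every $\epsilon>0$,
\begin{equation}\label{young}
|hz|\le\epsilon G+C_\epsilon(|\Phi|+|z|)^{p-1}z^2 .
\end{equation}
Suppose that $\Phi$ is homogeneous of degree $-a$ and that $\psi$ is locally absolutely continuous along rays from the origin. The chain rule gives $(S+2a+2)G=h(S+a)\psi$. Equivalently,
\begin{equation}\label{key}
h\,(S+1)\psi=(S+4)G-(1-a)(2G-h\psi).
\end{equation}
The term $(S+4)G$ is the spacetime divergence of the vector field $GS$, which is tangent to $\pa\Gamma$.

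\section{The self-similar solution}\label{s:ss}

This section proves Theorem \ref{thm:ss}.

\subsection{The profile in $\{u<0\}$}
Write $\Phi=r^{-a}g(y,\omega)$, where $t/r=\cos y$ and $0<y\le\pi/2$. With $A=-\Delta_\omega+a(1-a)>0$, the problem becomes
\begin{equation}\label{prof}
g_{yy}+(2a-1)\cot y\;g_y+Ag+f(g)=0,\qquad(g,g_y)|_{y=\pi/2}=(g_0,-g_1).
\end{equation}

\begin{lemma}
Problem \eqref{prof} has a solution with $(g,g_y)\in C((0,\pi/2];H^3\times H^2(\Sp))$, and $g$ is bounded.
\end{lemma}

\begin{proof}
Since $f\in C^3$, it is locally Lipschitz on $H^2(\Sp)$. So it suffices to prove a priori bounds. Let $\beta=\max(2a-1,0)<1$. Then
\begin{equation}\label{beta}
\beta(p-2)<1,
\end{equation}
because $(2a-1)(p-2)=1-(p-3)^2/(p-1)$.

The energy $E=\frac12\|g_y\|_{L^2}^2+\frac12\|A^{1/2}g\|_{L^2}^2+\int F(g)$ satisfies $E_y\ge-2\beta\cot y\,E$. Hence $\|g\|_{H^1}\ls y^{-\beta}$. For $j=1,2$ let
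\[
N_j(y)=1+\sup_{y\le s\le\pi/2}s^\beta\|(g,g_y)(s)\|_{H^{j+1}\times H^j}.
\]
Integrating $g_y$ gives $\|g(y)\|_{H^j}\ls N_j(y)$. The linear energy estimate for $A^{j/2}g$ and Moser's inequality give
\begin{equation}\label{Nj}
N_j(y)\ls1+\int_y^{\pi/2}s^\beta\|g(s)\|_{L^\infty}^{p-1}\|g(s)\|_{H^j}\,ds .
\end{equation}
Fix a small $\epsilon>0$. Interpolation, and the two bounds just obtained for $\|g\|_{H^1}$, yield
\[
\|g\|_{L^\infty}\ls\|g\|_{H^{1+\epsilon}}\ls y^{-\beta}N_1^\epsilon,\qquad\|g\|_{H^1}\ls y^{-\beta(p-1)\epsilon}N_1^{1-(p-1)\epsilon}.
\]
For $j=1$ the integrand in \eqref{Nj} is therefore $O(s^{-\beta(p-2)-\beta(p-1)\epsilon}N_1)$. By \eqref{beta} and Gronwall's inequality, $N_1\ls1$. For $j=2$ the integrand is then $O(s^{-\beta(p-2)}N_2)$, so $N_2\ls1$. Finally $\|g\|_{L^\infty}\ls\|g\|_{H^2}\ls N_2$.
\end{proof}

Thus $\Phi$ is a $C^1$ solution in $\{u<0\}$, and it satisfies \eqref{mild} there.

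\subsection{The profile in $\{u>0\}$}
Let $B=\Phi_\lin-\cW(\one_{u<0}f(\Phi))$. This function is homogeneous of degree $-a$ and is $O(v^{-a})$ by Lemma \ref{lem:fund}. It equals $\Phi$ in $\{u<0\}$, and $\Box B=0$ in $\Gamma$.

Identify $\{\tau=1\}$ with $\Hy$, and let $d$ be the distance from $(1,0)$, so that $v=\tau e^d$. For a function $W$ on $\Hy$,
\[
\Box(\tau^{-a}W)=\tau^{-a-2}\cL W,\qquad\cL:=-\Delta_{\Hy}-a(2-a).
\]
Since $-\Delta_{\Hy}\ge1$, we have $\cL\ge(1-a)^2>0$. The Green function of $\cL$ is $e^{-(1-a)d}/(4\pi\sinh d)$. Substituting $\sigma=1-e^{-2d}$ in \eqref{rest} at $P=(1,0)$, and using Lorentz and scale invariance, we find
\begin{equation}\label{green}
\cW(\one_\Gamma\tau^{-a-2}H)=\tau^{-a}\cL^{-1}H\quad\text{in }\Gamma
\end{equation}
for continuous $H=O(e^{-(a+2)d})$.

Write $B=\tau^{-a}W_0$ in $\Gamma$. Then $\cL W_0=0$ and $|W_0|\ls e^{-ad}$. The function $Z=C\sinh((1-a)d)/\sinh d$ also solves $\cL Z=0$, and $Z\sim e^{-ad}$. Choose $C$ so that $Z\ge2|W_0|$. Interior elliptic estimates give $|\nabla W_0|+|\nabla Z|\ls Z$.

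Since $W_0\in L^{p+1}(\Hy)$, the convex coercive functional
\[
\tfrac12\langle\cL w,w\rangle+\int_{\Hy}F(W_0+w)
\]
has a minimiser $w\in H^1\cap L^{p+1}$. With $W=W_0+w$, it solves $\cL w+f(W)=0$.

We claim that $|W|\le Z$. Let $z=(W-Z)_+$. Where $z>0$ we have $w\ge Z-W_0\ge Z/2$, so $Z-W_0$ and its gradient are $O(|w|)$ there. It follows that $z\in H^1\cap L^{p+1}$. It also follows, by inserting cutoffs, that $\cL(Z-W_0)=0$ may be tested against $z$. Subtracting the result from the equation for $w$ gives
\[
\langle\cL z,z\rangle=-\int f(W)z\le0.
\]
So $z=0$. The lower bound is proved in the same way.

Hence $W\in C^2$, $f(W)\in L^2$ and $w=-\cL^{-1}f(W)$. Set $\Phi=\tau^{-a}W$ in $\Gamma$. By \eqref{green}, \eqref{mild} holds off $\pa\Gamma$, and we use its right-hand side to define $\Phi$ on $\pa\Gamma$.

That right-hand side is continuous for $t>0$. For $\Phi_\lin$ this holds because $r^{-a-1}$ is uniformly integrable on the spheres in Kirchhoff's formula. For $\cW f(\Phi)$, the region $v\le s$ contributes $O(s^{1-a}/v)$. The rest is continuous by dominated convergence, since $\pa\Gamma$ meets every backward cone in a null set.

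Finally, $W$ tends to $0$ at infinity. At a positive maximum, $a(2-a)W-f(W)=-\Delta W\ge0$, and the same argument applies to $-W$. This proves \eqref{univ}.

\subsection{Uniqueness}
Let $\phi$ be any solution of \eqref{mild}, not assumed homogeneous, and use the notation \eqref{rel}. Lemma \ref{lem:gron} with $C_0=0$ gives $\psi=0$ in $\{u<0\}$. So $\psi=-\cW h$, where $h=O(t^{-2-a})$ vanishes outside $\Gamma$. By Lemma \ref{lem:dil}, $S\psi\in L^2_{\rm loc}$ and $\int_{J(P)}h(S+1)\psi\le0$.

Let $I(\lambda)=\int_{J((\lambda,0))}G$. Integrate \eqref{key} over $J((\lambda,0))\cap\{t>\delta\}$ and let $\delta\to0$. The boundary term at $t=\delta$ is $O(\delta^{2-2a})$, and the one on the backward cone is $\lambda I'(\lambda)$. Since $2G-h\psi\le G$, we obtain
\[
\lambda I'(\lambda)\le(1-a)I(\lambda)\quad\text{for almost every }\lambda .
\]
Thus $\lambda^{a-1}I(\lambda)$ is nonincreasing. It tends to $0$ as $\lambda\to0$, because $I(\lambda)\ls\lambda^{2-2a}$. Hence $I=0$ and $\psi=0$. This completes the proof of Theorem \ref{thm:ss}. \qed

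\section{The estimates in $\{u\le-R\}$}\label{s:ext}

\subsection{Asymptotically homogeneous tails}

\begin{proposition}\label{prop:ext}
Under the hypotheses of Theorem \ref{thm:main}, there is $R_0\ge1$ such that $|\phi-\Phi|\ls v^{-k}$ in $\{u\le-R_0\}$. Moreover,
\begin{equation}\label{dt}
|\pa_t\Phi|\ls|u|^{k-a-1}v^{-k}\quad\text{in }\{u<0\}.
\end{equation}
\end{proposition}

\begin{proof}
Since $k>a$, the bound \eqref{data} also holds for $r\le1$. So $\phi_\lin-\Phi_\lin=O(v^{-k})$. Suppose that $|\psi|\le v^{-a}$ on $D=\{u\le-R_0,\ v\le V\}$. Then $|h|\ls v^{-2}|\psi|$ on $D$, and Lemma \ref{lem:gron} gives $|\psi|\le Cv^{-k}$ there, with $C$ independent of $R_0$ and $V$. If $R_0$ is large, this improves the supposition by a factor of $2$. A continuity argument in $V\ge R_0$ proves the first claim.

The function $\pa_t\Phi$ solves $\Box z+f'(\Phi)z=0$ in $\{u<0\}$. On $\{r\ge1\}$ its data satisfy the hypothesis of Lemma \ref{lem:fund}(a), up to a constant. Lemma \ref{lem:gron} gives \eqref{dt} on $\{u=-1\}$, and homogeneity gives it in all of $\{u<0\}$.
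\end{proof}

\subsection{General critical tails}\label{ss:crit}

\begin{proposition}\label{prop:crit}
Under the hypotheses of Theorem \ref{thm:crit}, $|\phi|\ls v^{-a}$ in $\{u\le-1\}$.
\end{proposition}

\begin{proof}
Here $\frac12<a<1$. Let $M$ be the supremum of $v^a|\phi|$ over the compact set $\{u\le-1,\ v\le V\}$, and let $P=(t_0,x_0)$ belong to that set. Rescale so that $|x_0|=1$, and hence $t_0<1$. The scaling preserves $M$ and the bound $|\phi_0|+r|\nabla\phi_0|+r|\phi_1|\ls r^{-a}$.

Parametrise the backward cone $\cC$ of $P$ by $x=x_0-\rho\omega$, $0\le\rho\le t_0$. Let $\theta$ and $\alpha$ be the angles that $\omega$ and $x$ make with $x_0$. On $\cC$ we have $|u|\ge r+\rho-1$, and therefore
\begin{equation}\label{geom}
|u|\ge\rho(1-\cos\theta),\qquad|u|\ge r(1-\cos\alpha).
\end{equation}

\emph{Two flux bounds.} The energy identity on $J(P)\cap\{u\le-s\}$ gives $\int_{\cC\cap\{|u|\ge s\}}F(\phi)\,dx\ls s^{1-2a}$. Summing over dyadic $s\le2$,
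\begin{equation}\label{flux1}
\int_\cC|u|^\gamma F(\phi)\,dx\ls1\qquad\text{for }\gamma>2a-1 .
\end{equation}
Next let $\Psi=r\phi$, $L=\pa_t+\pa_r$ and $\underline L=\pa_t-\pa_r$, and let $\nabla'$ be the angular part of $\nabla$. Multiplying the equation for $\Psi$ by $L\Psi$ gives the spacetime identity
\[
\operatorname{div}\Big(\tfrac12(L\Psi)^2\underline L+\big(\tfrac12|\nabla'\Psi|^2+r^2F(\phi)\big)L-(L\Psi)\nabla'\Psi\Big)=-\frac{(L\Psi)^2}r-(p-3)rF(\phi)\le0 .
\]
With $c=\omega\cdot x/r$, the flux density through $\cC$ is
\[
\tfrac{1+c}2(L\Psi)^2+\tfrac{1-c}2|\nabla'\Psi|^2+(L\Psi)\,\omega\cdot\nabla'\Psi+(1-c)r^2F(\phi).
\]
The first three terms have a nonnegative sum, and $2(1-c)r^2\ge|x\times\omega|^2=\sin^2\theta$. The flux through $t=0$ is at most $C\int_{r\le2}r^{-2a}dx$. Hence
\begin{equation}\label{flux2}
\int_\cC\sin^2\theta\,F(\phi)\,dx\ls1 .
\end{equation}
Put $m=|u|^{2\gamma/3}(\sin\theta)^{2/3}$ for $\rho\le\frac12$, and $m=|u|^\gamma$ for $\rho>\frac12$. By \eqref{flux1}, \eqref{flux2} and H\"older's inequality, $\int_\cC m|\phi|^{p+1}dx\ls1$.

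\emph{The pointwise bound.} Let $\delta>0$ and $q=(p+1)/(2-\delta)$. Duhamel's formula and H\"older's inequality give
\[
|\phi(P)|\ls1+M^{1-\delta}\int_\cC\frac{|\phi|^{p-1+\delta}}{r^a\rho}\,dx\ls1+M^{1-\delta}\Big(\int_\cC m^{1-q}(r^a\rho)^{-q}\,dx\Big)^{1/q}.
\]
At the limiting values $\delta=0$ and $\gamma=2a-1$ we have $q=1+1/a$. By \eqref{geom}, the parts $\rho\le\frac12$ and $\rho>\frac12$ of the last integral are then bounded by multiples of
\[
\int_{\Sp}\int_0^{1/2}\rho^{-\frac{a+1}{3a}}(\sin\theta)^{-\frac{8a-2}{3a}}\,d\rho\,d\omega
\quad\text{and}\quad
\int_{r\le2}r^{-3-a+\frac1a}(1-\cos\alpha)^{-2+\frac1a}\,dx .
\]
Both converge because $\frac12<a<1$. The conditions for convergence are strict inequalities, so they persist for small $\delta>0$ and for $\gamma$ slightly above $2a-1$. Thus $M\ls1+M^{1-\delta}$ uniformly in $V$.
\end{proof}

\section{The iteration in $\{u>0\}$}\label{s:int}

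\subsection{Setting up the problem}
We move the initial time to $t=1$, so that the cone bounding the exterior region has its vertex at the origin. Until Section \ref{ss:end} we work under the following assumptions.

Let $p>3$ and $a\le k<1$. Let $\Phi$ be a solution given by Theorem \ref{thm:ss}, possibly zero, and let $\phi$ be a $C^2$ solution on $\{t\ge1\}$. We use the notation \eqref{rel} and put $\xi=(S+a)\phi$, so that $\Box\xi+f'(\phi)\xi=0$. We assume that
\begin{align}
|\psi+\cW_1h|+|\xi+\cW_1(f'(\phi)\xi)|&\ls v^{-k}&&\text{for }t\ge1,\label{H1}\\
|\psi|&\ls v^{-k}&&\text{for }r\ge t\ge1.\label{H2}
\end{align}
The two quantities in \eqref{H1} are the free evolutions of $\psi$ and $\xi$. Decompose
\[
\psi=b+\chi,\qquad\chi:=-\cW_1(\one_\Gamma h).
\]
The functions $\psi,h,G,\xi,b$ are extended by zero to $t<1$.

\begin{lemma}\label{lem:b}
For $t>1$ we have $|b|+|Sb|\ls v^{-k}$.
\end{lemma}

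\begin{proof}
By \eqref{H2}, $|f'(\phi)|\ls v^{-2}$ and $|h|\ls v^{-2-k}$ for $r\ge t\ge1$. Lemma \ref{lem:gron} then gives $|\xi|\ls v^{-k}$ in that region. The bound for $b=(\psi+\cW_1h)-\cW_1(\one_{u<0}h)$ follows from Lemma \ref{lem:fund}.

We have $\Box(S+a)=(S+a+2)\Box$ and $S\one_\Gamma=0$. Since $\Phi$ is homogeneous, $(S+a)\psi=\xi$ and $(S+a+2)h=f'(\phi)\xi$ for $t>1$. Therefore, as distributions,
\[
(S+a)\chi=-\cW_1(\one_\Gamma f'(\phi)\xi)-z,
\]
where $z$ is the free wave with data $(0,\one_{r<1}h(1))$ at $t=1$. This velocity is bounded and compactly supported, so $z=O(v^{-k})$. Hence
\[
(S+a)b=\big(\xi+\cW_1(f'(\phi)\xi)\big)-\cW_1(\one_{u<0}f'(\phi)\xi)+z=O(v^{-k}).\qedhere
\]
\end{proof}

\subsection{The relative dilation estimate}
For $P\in\Gamma$, let $Q(P)$ be as in Lemma \ref{lem:dil}, with $H=-\one_\Gamma\one_{t>1}h$. Define
\[
K(P)=J(P)\cap\Gamma\cap\{t\ge1\},\qquad I(P)=\int_{K(P)}G\,dx\,dt,\qquad\cG(P)=\frac\pi2\tau^4\int G\sigma^2\,d\mu .
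\]
Computing in the rest frame shows that $\cG(P)$ is the flux of $GS$ through the part of the backward cone in $K(P)$. It also shows that $\lambda\frac d{d\lambda}I(\lambda P)=\cG(\lambda P)$.

\begin{proposition}\label{prop:dil}
Let $a\le\kappa\le k$, and assume one of the following:
\begin{enumerate}
\item[(i)] $\kappa<(1+a)/2$;
\item[(ii)] $|\psi|\ls v^{-\kappa_0}$ in $\Gamma$, where $\kappa_0\ge a$ and $2\kappa\le3\kappa_0-a$.
\end{enumerate}
Then
\begin{equation}\label{E}
Q(P)+\cG(P)+I(P)\ls U^{2-2\kappa}\qquad\text{for all }P\in\Gamma .
\end{equation}
\end{proposition}

\begin{proof}
The function $G$ is continuous on $\{t\ge1\}$ and is $C^1$ along rays from the origin. Integrating \eqref{key} over $K=K(P)$ gives
\begin{equation}\label{id}
Q(P)+\cG(P)=(1-a)\int_K(2G-h\psi)+\int_Kh\,(S+1)b+\int_{K\cap\{t=1\}}G\,dx .
\end{equation}
Let $\omega_P$ be the direction of the spatial part of $P$, chosen arbitrarily if $r_P=0$. On $K$ we have $t-U\le x\cdot\omega_P$ and $r<t$. So the slice of $K$ at time $t$ has volume $O(\min(t^3,tU^2))$. Since $0<\kappa<1$,
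\begin{equation}\label{vol}
\int_Kv^{-2-2\kappa}\,dx\,dt\ls U^{2-2\kappa},\qquad\int_{K\cap\{t=1\}}G\,dx\ls\min(1,U^2)\le U^{2-2\kappa}.
\end{equation}
By \eqref{young} and Lemma \ref{lem:b},
\[
|h(S+1)b|\le\epsilon G+C_\epsilon v^{-2-2\kappa}.
\]
In case (i) we use $2G-h\psi\le G$ and set $\nu=1-a+\epsilon$. In case (ii), \eqref{cubic} gives $|2G-h\psi|\ls v^{-2+a-3\kappa_0}\le v^{-2-2\kappa}$, and we set $\nu=\epsilon$. In both cases $\nu<2-2\kappa$ for small $\epsilon$, and \eqref{id} and \eqref{vol} yield
\begin{equation}\label{ode}
Q(P)+\cG(P)\le\nu I(P)+CU^{2-2\kappa}.
\end{equation}
Apply this at $\lambda P$ and use $Q\ge0$. We find
\[
\frac d{d\lambda}\big(\lambda^{-\nu}I(\lambda P)\big)\le CU^{2-2\kappa}\lambda^{1-2\kappa-\nu}.
\]
Since $I(\lambda P)=0$ for small $\lambda$, integration over $(0,1)$ bounds $I(P)$. Then \eqref{ode} gives \eqref{E}.
\end{proof}

\subsection{From the dilation estimate to pointwise bounds}

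\begin{proposition}\label{prop:ptw}
Let $a\le\kappa\le k$, and suppose that \eqref{E} holds. Assume that either $p\le5$ and $\kappa>a$, or $p<5$ and $\kappa=a$. Then $|\psi|\ls v^{-\kappa}$ in $\Gamma$.
\end{proposition}

\begin{proof}
Let $M$ be the supremum of $t^\kappa|\psi|$ over $\Gamma\cap\{1\le t\le T\}$. It is finite by continuity. Let $P$ lie in this set. Since $|h|\ls v^{-2}|\psi|+|\psi|^p$, Lemma \ref{lem:b} gives
\[
t_P^\kappa|\psi(P)|\ls1+T_1+T_2,\qquad T_1=t_P^\kappa\,\cW_1(\one_\Gamma v^{-2}|\psi|)(P),\quad T_2=t_P^\kappa\,\cW_1(\one_\Gamma|\psi|^p)(P).
\]

\emph{The linear term.} Let $0<\epsilon<\frac12$. By Lemma \ref{lem:fund}(b), the region $v\le\epsilon V$ contributes $O(\epsilon^{1-\kappa}M)$ to $T_1$. On its complement we use $|\psi|\le|b|+|\chi|$. The function $b$ contributes $O(1)$. By \eqref{rest}, \eqref{hardy} and \eqref{E}, the contribution of $\chi$ is at most a multiple of
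\[
\epsilon^{-2}V^{\kappa-2}\tau\,Q(P)^{1/2}\ls\epsilon^{-2}V^{\kappa-2}\tau U^{1-\kappa}\le\epsilon^{-2}.
\]
Thus
\begin{equation}\label{T1}
T_1\ls\epsilon^{1-\kappa}M+\epsilon^{-2}.
\end{equation}

\emph{The nonlinear term.} On the backward cone of $P$ put $Y=\tau^a\psi$ and $\Lambda=t_P/t$. Here $\tau=\sqrt{UV}$ is the value at $P$. By \eqref{rest},
\begin{equation}\label{T2}
T_2\le M\int|Y|^{p-1}\Lambda^\kappa\sigma\,d\mu .
\end{equation}
By Proposition \ref{prop:dil}(i), \eqref{E} also holds with $a$ in place of $\kappa$. The two versions, with \eqref{hardy} and \eqref{convex}, give
\begin{equation}\label{eta}
\int|Y|^{p+1}\sigma^2\,d\mu+\int(\tau^a\chi)^2\,d\mu\ls\eta:=(U/V)^{1-a}\min\big(1,U^{-2(\kappa-a)}\big)\le1 .
\end{equation}
Take the boost along the third axis. The original time coordinate on the cone satisfies
\[
\Lambda^{-1}=(1-\sigma)+\frac\sigma2\Big(1-\frac{r_P}{t_P}n_3\Big)\ge\max\Big(1-\sigma,\ \frac{1-n_3}4,\ \frac U{2V}\Big).
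\]
So $\mu\{\Lambda>s\}\ls s^{-2}$ and $\Lambda\le2V/U$. As $(p+1)/2>2$ and $(1-a)(p-1)=p-3$, it follows that
\begin{equation}\label{Lam}
\|\Lambda\|_{L^{(p+1)/2}(\mu)}\ls(V/U)^{\frac{p-3}{p+1}}\le\eta^{-\frac{p-1}{p+1}}.
\end{equation}

On $\{\sigma\ge\frac12\}$, H\"older's inequality with \eqref{eta} and \eqref{Lam} bounds the integral in \eqref{T2} by a multiple of
\[
\eta^{\frac{p-1}{p+1}}\|\Lambda\|_{L^{(p+1)/2}(\mu)}^\kappa\ls\eta^{(1-\kappa)\frac{p-1}{p+1}} .
\]
On $\{\sigma\le\frac12\}$ we have $\Lambda\le2$, so $\tau^a|b|\ls1$ and $\int_{\sigma\le1/2}Y^2d\mu\ls1$. Since $0<p-3\le2$,
\[
\int_{\sigma\le1/2}|Y|^{p-1}\sigma\,d\mu\le\Big(\int|Y|^{p+1}\sigma^2d\mu\Big)^{1/2}\Big(\int_{\sigma\le1/2}|Y|^{p-3}d\mu\Big)^{1/2}\ls\eta^{1/2}.
\]
Hence, for some $c>0$,
\begin{equation}\label{T2b}
T_2\ls\eta^cM .
\end{equation}

\emph{Conclusion when $\kappa>a$.} Here $\eta\to0$ as $V\to\infty$, uniformly in $U$. Choose $\epsilon$ small. Then \eqref{T1} and \eqref{T2b} give $t_P^\kappa|\psi(P)|\le C+M/2$ whenever $V\ge V_0$, with $C$ and $V_0$ independent of $T$. On $\{v\le V_0,\ t\ge1\}$ the function $\psi$ is bounded. So $M\ls1$ uniformly in $T$.

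\emph{Conclusion when $\kappa=a$ and $p<5$.} If $U\le\epsilon_0V$ with $\epsilon_0$ small, \eqref{T2b} suffices as before. Otherwise $\tau\sim V$, and we split $T_2$ at $\sigma=\sigma_0\le\frac12$. H\"older's inequality and \eqref{eta} give
\[
T_2\ls M\Big(\int_0^{\sigma_0}\sigma^{\frac{3-p}2}d\sigma\Big)^{\frac2{p+1}}+\Big(\frac{t_P}\tau\Big)^a\int_{\sigma\ge\sigma_0}|Y|^p\,d\mu\ls\sigma_0^{\frac{5-p}{p+1}}M+C(\epsilon_0,\sigma_0).
\]
For small $\sigma_0$ we again obtain $M\le C+M/2$.
\end{proof}

\subsection{The iteration}

\begin{theorem}\label{thm:iter}
Assume \eqref{H1} and \eqref{H2}. Suppose that either $p\le5$ and $k>a$, or $p<5$ and $k=a$. Then $|\psi|\ls v^{-k}$ for $t\ge1$.
\end{theorem}

\begin{proof}
If $k=a$, apply Propositions \ref{prop:dil}(i) and \ref{prop:ptw} with $\kappa=a$. If $k>a$, the same propositions give $|\psi|\ls v^{-\kappa_1}$ for some $\kappa_1\in(a,k]$. Given the rate $\kappa_j$, Propositions \ref{prop:dil}(ii) and \ref{prop:ptw} give the rate
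\[
\kappa_{j+1}=\min\big(k,\ a+\tfrac32(\kappa_j-a)\big).
\]
This sequence reaches $k$ in finitely many steps.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:end}
From here on $\phi$ is again the solution of \eqref{eq}. We apply the preceding results to $\tilde\phi(t,x)=\phi(t-1,x)$. At $t=1$, the data of $\xi=(S+a)\tilde\phi$ are
\[
\big(\phi_1+(x\cdot\nabla+a)\phi_0,\ \ \Delta\phi_0-f(\phi_0)+(x\cdot\nabla+a+1)\phi_1\big).
\]
Note that $(x\cdot\nabla+a)\Phi_0=(x\cdot\nabla+a+1)\Phi_1=0$. So Lemma \ref{lem:fund}(a) gives the bound for $\xi$ in \eqref{H1}, both under \eqref{data} and, with $k=a$, under \eqref{critdata}.

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Take $\Phi=0$ and $k=a$. The bound for $\psi$ in \eqref{H1} follows from Lemma \ref{lem:fund}(a), and \eqref{H2} is Proposition \ref{prop:crit}. Now apply Theorem \ref{thm:iter}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
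Fix any $R\ge R_0$, with $R_0$ as in Proposition \ref{prop:ext}. Replacing $\phi$ by $R^a\phi(Rt,Rx)$, which leaves $\Phi$ unchanged, we may assume that $|\phi-\Phi|\ls v^{-k}$ in $\{u\le-1\}$. Since $k>a$, integrating \eqref{dt} gives $|\Phi(t,x)-\Phi(t-1,x)|\ls v^{-k}$ for $r\ge t\ge1$. This proves \eqref{H2} for $\psi=\tilde\phi-\Phi$.

For \eqref{H1}, write
\[
\psi+\cW_1h=\phi_\lin(t-1)-\Phi_\lin(t)+\cW(\one_{t<1}f(\Phi)).
\]
Each term is bounded for $t\ge1$, so we may assume that $v\ge2$. Three applications of Lemma \ref{lem:fund}(a) then suffice.
\begin{itemize}
\item By \eqref{data}, $\phi_\lin(t-1)-\Phi_\lin(t-1)=O(v^{-k})$.
\item Split $(\Phi_0,\Phi_1)$ by a smooth cutoff at $r\sim1$. The free wave from the inner part is $O(v^{-k})$, and so is the time derivative of the free wave from the outer part. Hence $\Phi_\lin(t)-\Phi_\lin(t-1)=O(v^{-k})$.
\item We have $|f(\Phi(s,x))|\ls s^{k-a-1}r^{-k-1}$, and $s^{k-a-1}$ is integrable on $(0,1)$. Duhamel's formula gives $\cW(\one_{t<1}f(\Phi))=O(v^{-k})$.
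\end{itemize}

Suppose that $p\le5$. Apply Theorem \ref{thm:iter} and undo the translation and the scaling. For each fixed $R\ge R_0$ we get
\begin{equation}\label{shift}
|\phi(t,x)-\Phi(t+R,x)|\ls v^{-k}.
\end{equation}
It remains to remove the shift. Subtract the estimates \eqref{shift} for $R_0$ and $2R_0$, and rescale. This gives
\[
|\Phi(t+2\delta,x)-\Phi(t+\delta,x)|\ls\delta^{k-a}v^{-k}\qquad\text{for all }\delta>0 .
\]
Sum over $\delta=2^{-j}R_0$, $j\ge1$, and use the continuity of $\Phi$. We obtain $|\Phi(t+R_0,x)-\Phi(t,x)|\ls v^{-k}$, which together with \eqref{shift} proves \eqref{main}.

Suppose that $p>5$. Proposition \ref{prop:dil}(i) still applies with some $\kappa>a$. Taking $P=(\lambda T,0)$ in \eqref{E}, we get for each fixed $T$
\[
\int_{J((T,0))\cap\Gamma}|\lambda^a\psi(\lambda t,\lambda x)|^{p+1}\,dx\,dt\ls\lambda^{2a-2}I(P)\ls T^{2-2\kappa}\lambda^{-2(\kappa-a)}\to0 .
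\]
Outside $\Gamma$, \eqref{H2} gives $|\lambda^a\psi(\lambda t,\lambda x)|\ls\lambda^{a-k}v^{-k}$. So $\lambda^a\phi(\lambda t-1,\lambda x)\to\Phi$ in $L^{p+1}_{\rm loc}(\{t>0\})$. Translation by $1/\lambda$ in time does not change this limit.
\end{proof}

\begin{remark}[Tails without a rate]
Let $3<p<5$ and assume \eqref{critdata}. Suppose only that $r^a\phi_0(r\omega)\to g_0(\omega)$ and $r^{a+1}\phi_1(r\omega)\to g_1(\omega)$ as $r\to\infty$, with $g_0,g_1$ smooth. Then $\lambda^a\phi(\lambda t,\lambda x)\to\Phi$ in $L^2_{\rm loc}$.

Indeed, the rescaled data converge in $L^2_{\rm loc}\times L^{6/5}_{\rm loc}$, so their free evolutions converge in $L^2_{\rm loc}$. The rescaled solutions are uniformly $O(v^{-a})$ by Theorem \ref{thm:crit}. Their Duhamel terms are precompact in $L^2_{\rm loc}$, by Lemma \ref{lem:fund}(b) for the source near the origin and by the energy estimate for the rest. Every limit point solves \eqref{mild}, and hence equals $\Phi$.
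\end{remark}

\end{document}
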